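\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{rek}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Ub}{\overline{U}}
\newcommand{\cK}{\mathcal{K}}

\title{The diameter of the minimal spanning tree of random triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 60D05, 05C80, 46L54}

\begin{document}

\begin{abstract}
We give independent uniform labels to the edges of a uniform planar triangulation with $n$ faces and study its minimal spanning tree, which records bond percolation at all parameters at once. We prove that the diameter of this tree is $n^{\theta+o(1)}$. The number $4\theta-1$ is the growth rate of an explicit two-particle Feynman--Kac functional, and $0.389<\theta\leq 0.45$. To our knowledge, this is the first planar model in which the length exponent of the minimal spanning tree is shown to exist and is identified.

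The proof rests on an exact formula, valid at every finite perimeter, for the mean tree distance between two boundary vertices of a Boltzmann triangulation. It comes from the fact that varying the percolation parameter acts on the generating function of clusters as a free Brownian motion.
\end{abstract}

\maketitle

\section{Introduction}

The minimal spanning tree of a graph with independent edge labels is the skeleton of the standard coupling of bond percolation: at every parameter, it spans each cluster. Its intrinsic geometry is well understood in mean field. On the complete graph its diameter is of order $n^{1/3}$ \cite{ABR}, and it has a scaling limit as a metric space \cite{ABGM}. Much less is known in two dimensions. Subsequential limits of its paths were constructed in \cite{ABNW}, and convergence was proved on the triangular lattice in \cite{GPS}, in a topology that forgets the lengths of paths. The length exponent is about $1.22$ in simulations \cite{WW}. We know of no proof that it exists, and of no exact prediction.

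On random triangulations, percolation at a \emph{fixed} parameter is now well understood. Thresholds were found by peeling \cite{An,AC}, interfaces were described in \cite{CK}, and conformal invariance of site percolation was proved in \cite{HS}. Bernardi, Curien and Miermont \cite{BCM} showed that clusters are Boltzmann maps and determined their weights. They were led to the stable maps, whose bipartite scaling limit was obtained in \cite{CMR}; see \cite{Me} for further exponents. In this paper we use the island decomposition of \cite{BCM} at all parameters simultaneously, and we determine the diameter exponent of the minimal spanning tree.

Here is the mechanism in outline. We delete edges by decreasing label, so that the tree consists of the edges that are bridges when they are deleted. We shall see that:
\begin{itemize}
\item[(a)] the generating function of cluster boundaries evolves by free convolution with the semicircle law;
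\item[(b)] the mean tree distance is a Feynman--Kac functional of two independent particles following this evolution;
\item[(c)] near the threshold $p_c=(2\sqrt3-1)/11$ the particles become self-similar, and the functional grows like $|p-p_c|^{-\Lambda}$.
\end{itemize}
The critical window of a triangulation with $n$ faces has width $n^{-1/4}$, and the diameter turns out to be $n^{(1+\Lambda)/4+o(1)}$.

\medskip\noindent\textbf{Labelled triangulations and the exponent.}
Let $M_n$ be uniform among rooted planar triangulations with $n$ faces, where $n$ is even and loops and multiple edges are allowed. Give its edges independent uniform labels in $[0,1]$. Let $\mathrm{MST}(M_n)$ be the spanning tree of least total label. Distances in this tree count edges.

We now define $\Lambda$. For $T>0$ and $y\in\mathbb{C}\setminus(-\infty,-4T^3/27]$, let $u_T(y)$ be the analytic solution of $u^3-Tu^2=y$ which is equivalent to $y^{1/3}$ at infinity. Let $(\eta_T)_{T\geq0}$ be the Markov process with $\eta_0=0$ and transitions
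\begin{equation}\label{eq:eta}
\E\Big[\frac1{y-\eta_{T'}}\,\Big|\,\eta_T\Big]=\frac{1}{u^3-Tu^2-\eta_T},\qquad u=u_{T'}(y),\quad T<T'.
\end{equation}
Write $\eta_T=-s_T^2(s_T+T)$ with $s_T\geq T/3$, let $s'$ be an independent copy of $s$, and put
\begin{equation}\label{eq:Lambda}
\Lambda=\lim_{S\to\infty}\frac1{\log S}\log\E\Big[\exp\Big(2\int_1^S U^*_T\,\dd T\Big)\Big],\qquad
U^*_T=\frac{s_T+s'_T}{s_T^2+s_Ts'_T+s_T'^2+T(s_T+s'_T)} .
\end{equation}

\begin{theorem}[Main result]\label{thm:main}
The limit \eqref{eq:Lambda} exists. Set $\theta=(1+\Lambda)/4$. For every $\eps>0$,
\[
\P\big(n^{\theta-\eps}\leq \mathrm{diam}(\mathrm{MST}(M_n))\leq n^{\theta+\eps}\big)\xrightarrow[n\to\infty]{}1,
\]
and $\E[\mathrm{diam}(\mathrm{MST}(M_n))]=n^{\theta+o(1)}$. Moreover,
\[
0.389\ldots=\frac94-\frac{27\sqrt3}{8\pi}\ \leq\ \theta\ \leq\ \frac9{20}.
\]
\end{theorem}

For comparison, $M_n$ itself has diameter of order $n^{1/4}$, and the stable map picture of \cite{BCM} gives $n^{3/8}$ for its largest critical cluster. Thus $\theta$ is strictly larger than both exponents. We have not found a closed form for $\Lambda$, and we do not prove that the rescaled tree converges.

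The second result is the exact formula behind Theorem \ref{thm:main}. The total weight $W_\ell$ of critical Boltzmann triangulations with perimeter $\ell$ is the $\ell$-th moment of a probability measure $\rho$. Let $\rho_t$ be the free convolution of $\rho$ with the semicircle law of variance $t$. Let $\xi,\xi'$ be independent copies of Biane's Markov process with marginals $\rho_t$, recalled in Section \ref{sec:free}. We write $f[\lambda,\mu]=(f(\lambda)-f(\mu))/(\lambda-\mu)$ and $h_j(\lambda,\mu)=(\lambda^j-\mu^j)/(\lambda-\mu)$, and we set
\[
Q_t(\lambda)=2\,\mathrm{p.v.}\!\int\frac{\rho_t(\dd\nu)}{\lambda-\nu},\qquad U_t(\lambda,\mu)=-Q_t[\lambda,\mu].
\]

\begin{theorem}[Mean distance]\label{thm:exact}
In a labelled critical Boltzmann triangulation with perimeter $\ell=\ell_1+\ell_2$, take two corners that cut the boundary into arcs of lengths $\ell_1$ and $\ell_2$. The mean distance between them in the minimal spanning tree is
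\[
\frac1{W_\ell}\int_0^\infty \E\Big[(h_{\ell_1}h_{\ell_2})(\xi_0,\xi'_0)\,\exp\Big(2\int_0^{t}U_a(\xi_a,\xi'_a)\,\dd a\Big)\Big]\dd t .
\]
\end{theorem}

\medskip\noindent\textbf{About the proofs.}
In Section \ref{sec:dec} we delete the boundary edge of highest label. This gives a branching process, and a linear equation for the mean distance. Section \ref{sec:gf} solves the equation and Section \ref{sec:exp} extracts its asymptotics. In Section \ref{sec:app} we show that distances along a percolation loop do not much exceed their mean, that any two vertices are linked by few loops, and that a long loop carries a long tree path.

Several tools are borrowed. The islands come from \cite{BCM}. The link between planar diagrams and spectral measures goes back to \cite{BIPZ}, and the process $\xi$ is due to Biane \cite{Bi2}. Its generator is a continuum version of the eigenvector flow of \cite{BY}. We also use the exploration of \cite{AC}, and the coding of a boundary by a Galton--Watson tree from \cite{CK}.

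\section{Percolation loops and deletion decomposition}\label{sec:dec}

\subsection{Maps}
A \emph{triangulation with perimeter} $\ell\geq0$ is a rooted planar map whose root face has degree $\ell$ and whose other faces are triangles. Its boundary need not be simple. The edges incident to the root face are called \emph{outer}. A map with $F$ triangles has weight $z^F$. Let $W_\ell$ be the total weight at perimeter $\ell$, and $W(x;z)=\sum_\ell W_\ell x^{-\ell-1}$. Unless $z$ is displayed or treated as a formal variable, it takes its critical value $z_0=432^{-1/4}$.

We use the following classical facts \cite{BIPZ,Bu}. Put $\gamma=3^{1/4}$ and $c_\pm=\gamma(\sqrt3-1\pm2)$. Then $W$ is the Cauchy transform of the law $\rho$ with density proportional to $(c_+-\lambda)^{3/2}(\lambda-c_-)^{1/2}$ on $[c_-,c_+]$, and
\begin{equation}\label{eq:param}
x=c_++\gamma\frac{u^2}{1-u},\qquad W(x)=\frac{1-u^2}{2\gamma}.
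\end{equation}
A triangulation with perimeter $\ell$ has of order $\ell^2$ triangles. In terms of $W$,
\begin{equation}\label{eq:vol}
W(c_+)-W(c_+;z)\geq c\,(z_0-z)^{3/4},\qquad \partial_zW(x)\leq C(x-c_+)^{-1/2}.
\end{equation}
The critical Boltzmann triangulation $M$ of the sphere has $n$ faces with probability of order $n^{-5/2}$, for even $n$. Conditionally on this event it has the law of $M_n$.

Constants $c,C>0$ change from line to line and may depend on $\eps$. An event holds \emph{with overwhelming probability} as $V\to\infty$ if its complement has probability $O(V^{-B})$ for every $B$.

\subsection{Loops, disks and islands}
For $t\geq0$ put
\[
p=\frac1{1+t},\qquad T=\frac{t}{2\sqrt3}-1 .
\]
An edge is \emph{$t$-open} if its label is at most $p$. Thus $T=-1$ means that all edges are open, and $T=0$, that is $t=t_c=2\sqrt3$, means $p=p_c$. We use $t$ and $T$ interchangeably.

The minimal spanning tree never contains the highest edge of a cycle. Consequently its restriction to a $t$-open cluster is the minimal spanning tree of that cluster.

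A \emph{$t$-loop} is the contour of a face of a $t$-open cluster. Its \emph{length} is the degree of that face, and its \emph{disk} is the map obtained by erasing the interior of the face. The erased part is a bond-island in the sense of \cite[Section 2.3]{BCM}: a triangulation with simple boundary whose inner edges touching the boundary are closed. Let $I_k$ be the total weight of islands of perimeter $k$, integrated over the inner labels, and let $v_k=p^kI_k$.

A \emph{$t$-disk} is a labelled triangulation with boundary whose outer edges are all $t$-open. At perimeter $\ell$ we give it the weight $p^{-\ell}z^F$ times Lebesgue measure on the labels. The total weight is
\[
W_\ell(t)=\sum z^F(1+t)^{\#\{\text{outer edges that are bridges}\}},
\]
and a \emph{random $t$-disk} is sampled from the normalized weight.

In $M$, the root edge is $t$-open and has a loop of length $\ell$ on its right with probability proportional to $v_\ell W_\ell(t)$. On this event the disk of the loop is a random $t$-disk. We need two results from \cite[Proposition 5.2]{BCM}. At $p_c$ the above probability is of order $\ell^{-10/3}$. For $p<p_c$, the number of vertices of the root cluster has an exponential tail.

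\begin{lemma}
The series $W_t(y)=\sum_\ell W_\ell(t)y^{-\ell-1}$ satisfies
\begin{equation}\label{eq:sub}
W_t(y)=W\big(y-tW_t(y)\big).
\end{equation}
\end{lemma}
\begin{proof}
Expand the power of $1+t$ by marking some outer bridges, each with weight $t$. Remove the marked bridges and keep the component of the root corner. If it has perimeter $j$, the rest consists of $j+1$ sequences of $t$-disks hanging from marked bridges: one in each corner, and two in the root corner. Hence $W_t(y)=\sum_jW_j\,y^{-j-1}(1-tW_t(y)/y)^{-j-1}$.
\end{proof}

\subsection{Deleting an outer edge}\label{sec:del}
For now, $\rho_t$ denotes the linear form $\lambda^\ell\mapsto W_\ell(t)$, and
\[
Q_t(\lambda)=p\lambda-\sum_{k\geq1}v_k\lambda^{k-1}.
\]
In Section \ref{sec:free} these are identified with the objects of the introduction. With the usual notation for higher divided differences, set
\[
\Delta_tf(\lambda)=\int f[\lambda,\lambda,\nu]\,\rho_t(\dd\nu),\qquad L_tf=\Delta_tf-Q_tf'.
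\]
Thus $\Delta_t\lambda^\ell=\sum_j(\ell-1-j)W_j(t)\lambda^{\ell-2-j}$. Equation \eqref{eq:sub} gives $\partial_tW_t=-W_t\,\partial_yW_t$, which can be written as
\begin{equation}\label{eq:burgers}
\partial_t\rho_t(f)=\rho_t(\Delta_tf).
\end{equation}

A \emph{segment} of type $(\ell_1,\ell_2)$ is a $t$-disk with two marked outer corners that cut its boundary into arcs of lengths $\ell_1$ and $\ell_2$. Let $D$ be the tree distance between these corners. Let $A_t(\lambda^{\ell_1},\lambda^{\ell_2})$ be the total weight of such segments, each counted $D$ times. We extend $A_t$ bilinearly.

\begin{proposition}
As formal power series in $z$, for all polynomials $f$ and $g$,
\begin{align}
\int Q_tf\,\dd\rho_t&=\iint f[\lambda,\mu]\,\dd\rho_t\,\dd\rho_t,\label{eq:tutte}\\
-\partial_tA_t(f,g)&=A_t(L_tf,g)+A_t(f,L_tg)\nonumber\\
&\quad+2\int A_t\big(f[\cdot,\nu],g[\cdot,\nu]\big)\rho_t(\dd\nu)+\iint f[\lambda,\mu]\,g[\lambda,\mu]\,\dd\rho_t\,\dd\rho_t .\label{eq:A}
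\end{align}
\end{proposition}

\begin{proof}
Delete an outer edge $e$ of a $t$-disk with perimeter $\ell$. If $e$ is a bridge, we get two $t$-disks whose perimeters add up to $\ell-2$. Otherwise $e$ borders an inner face, say of degree $k$, of the open cluster of the boundary. Erasing the island in that face leaves a $t$-disk with perimeter $\ell+k-2$. Both operations are bijective. Applied to the root edge, they give
\[
pW_\ell(t)=\sum_kv_kW_{\ell+k-2}(t)+\sum_{i+j=\ell-2}W_i(t)W_j(t),
\]
which is \eqref{eq:tutte}.

Now consider segments, and write $A(\ell_1,\ell_2)=A_t(\lambda^{\ell_1},\lambda^{\ell_2})$ and $\ell=\ell_1+\ell_2$. The derivative $\partial_p(p^\ell A)$ counts segments whose highest outer edge $e$ has label exactly $p$. We delete $e$ and divide by $p^{\ell-2}$. There are three cases.

If $e$ is not a bridge, it is the highest edge of a cycle of outer edges. The tree path uses neither $e$ nor the island, so $D$ is unchanged. When $e$ lies on the first arc, the contribution is $\ell_1\sum_kv_kA(\ell_1+k-2,\ell_2)$.

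If $e$ is a bridge with both sides on the first arc, it cuts off a disk that the path does not visit. The contribution is $\sum_j(\ell_1-1-j)W_j(t)A(\ell_1-2-j,\ell_2)$. These two cases have mirror images on the second arc.

If $e$ is a bridge with one side on each arc, the segment \emph{splits} into two segments, and $D=D'+1+D''$. Their types $(i_1,i_2)$ and $(j_1,j_2)$ satisfy $i_1+j_1=\ell_1-1$ and $i_2+j_2=\ell_2-1$. The contribution is
\[
\sum\Big(A(i_1,i_2)W_{j_1+j_2}(t)+W_{i_1+i_2}(t)A(j_1,j_2)+W_{i_1+i_2}(t)W_{j_1+j_2}(t)\Big).
\]
Finally $p^{2-\ell}\partial_p(p^\ell A)=\ell pA-\partial_tA$, and \eqref{eq:A} follows.
\end{proof}

The system \eqref{eq:A} is triangular. Indeed, the derivative in $p$ of $p^\ell A$ involves only unknowns of lower degree or of lower order in $z$, because every $v_k$ is divisible by $z$. Together with the condition $p^\ell A=0$ at $p=0$, it therefore has a unique formal solution. The same remark applies to the other systems below.

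The proof also describes a Markov branching process. Start from a random segment, increase $t$, and delete outer edges as they close. Given the history of the types, the current segments are independent random $t$-disks. A segment of type $(\ell_1,\ell_2)$ splits at rate
\begin{equation}\label{eq:rate}
\kappa_t(\ell_1,\ell_2)=\frac1{W_\ell(t)}\iint h_{\ell_1}h_{\ell_2}\,\dd\rho_t\,\dd\rho_t .
\end{equation}
The distance $D$ is the total number of splits. Its mean is $m_t(\ell_1,\ell_2)=A_t(\lambda^{\ell_1},\lambda^{\ell_2})/W_\ell(t)$.

\section{Mean distances via generating functions}\label{sec:gf}

\subsection{Free convolution}\label{sec:free}
Equation \eqref{eq:sub} characterizes the Cauchy transform of the free convolution of $\rho$ with a semicircle law of variance $t$ \cite{Bi1}. So $\rho_t$ is this probability measure. For $t<t'$, the map $\omega_{t,t'}(y)=y-(t'-t)W_{t'}(y)$ preserves the upper half-plane, and $W_{t'}=W_t\circ\omega_{t,t'}$. Following \cite{Bi2}, let $\xi$ be the Markov process with initial law $\rho$ and transitions
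\begin{equation}\label{eq:xi}
\E\Big[\frac1{y-\xi_{t'}}\,\Big|\,\xi_t\Big]=\frac1{\omega_{t,t'}(y)-\xi_t}.
\end{equation}
Then $\xi_t$ has law $\rho_t$. The process is continuous in probability, and we take a measurable version.

The support of $\rho_t$ is an interval containing $[c_-,c_+]$. Its endpoints are
\[
R_t=\inf_{x\geq c_+}\big(x+tW(x)\big)\qquad\text{and}\qquad -\inf_{x\geq |c_-|}\big(x-tW(-x)\big).
\]
Since $|c_-|<c_+$ and $|W(-x)|<W(x)$, the left endpoint has modulus strictly less than $R_t$.

The series in \eqref{eq:tutte} have nonnegative terms, apart from the one coming from $p\lambda$. Hence they converge at $z_0$, and $\sum v_k\lambda^{k-1}$ has radius at least $R_t$. Then \eqref{eq:tutte} shows that, on the support, $Q_t$ is twice the principal value of $W_t$, as in the introduction.

\subsection{The potential in closed form}
Put $c(t)=c_++t/(2\gamma)$ and $X=(y-c(t))/\gamma$. By \eqref{eq:param} and \eqref{eq:sub},
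\begin{equation}\label{eq:cubic}
X=\frac{u^3}{1-u}-Tu^2,\qquad W_t(y)=\frac{1-u^2}{2\gamma}.
\end{equation}
The quadratic term changes sign at $T=0$, which recovers the value of $p_c$. Write $\Ub_T=2\sqrt3\,U_t$, so that $U_t\,\dd t=\Ub_T\,\dd T$. For points $\lambda,\mu$ of the support, write $d=R_t-\lambda$ and $d'=R_t-\mu$.

\begin{lemma}\label{lem:edge}
The following hold uniformly for $T\geq-1$ in a bounded set.
\begin{itemize}
\item[(i)] The density of $\rho_t$ is at most $C(|T|+d^{1/3})^2$. Near $R_t$ it is of order $d^{2/3}$ if $d\geq|T|^3$. If $d\leq |T|^3$, it is of order $(Td)^{1/2}$ for $T>0$ and $|T|^{-5/2}d^{3/2}$ for $T<0$.
\item[(ii)] We have $-C\leq \Ub_T\leq C/(|T|+d^{1/3}+d'^{1/3})$. Moreover $\Ub_T\leq 2/|T|$ for $T<0$, and $\Ub_T\leq 1/T-2/(1+T)$ for all $T>0$.
\item[(iii)] Let $y_t=c(t)+\gamma\max(0,-T)^3/8$. Then $v_k\leq Cy_t^{-k}$ and $y_t-R_t\geq c|T|^3$.
\end{itemize}
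\end{lemma}

\begin{proof}
The right endpoint is at $X=0$ if $T\leq0$. If $T>0$ it is at $X=\min_{0<u<1}(u^3/(1-u)-Tu^2)\asymp-T^3$. The density is $|\mathrm{Im}\,u^2|/(2\pi\gamma)$. Inverting \eqref{eq:cubic} near this endpoint gives (i).

For $T>-1$, equation \eqref{eq:cubic} is the cubic $(1+T)u^3-Tu^2+Xu-X=0$. On the support it has two conjugate roots $u,\bar u$ and a third root $-s\leq0$. With $\hat s=s/(1+s)$ we have $X=-s^2(\hat s+T)$, so $\hat s+T\geq0$. Using the sum of the squares of the three roots,
\[
Q_t=\frac{2-u^2-\bar u^2}{2\gamma}=\mathrm{const}+\frac1{2\gamma}\Big(s^2+\frac{2X}{1+T}\Big).
\]
Taking divided differences gives, for $s\geq s'$,
\begin{equation}\label{eq:U}
\Ub_T=\frac{s+s'}{(s+s')(\hat s'+T)+\dfrac{s^2}{(1+s)(1+s')}}-\frac2{1+T}.
\end{equation}
For $T\geq-1/2$ we have $s\asymp|T|+d^{1/3}$. So \eqref{eq:U} gives the first claim of (ii) in that range, and it also gives the last claim.

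The series $U_t+p=\sum v_kh_{k-1}$ has nonnegative coefficients. Its modulus is therefore largest at $\lambda=\mu=R_t$. For $T<0$ this point has $\hat s=\hat s'=|T|$, and there \eqref{eq:U} equals $2/|T|$. This completes (ii).

For (iii), continue the roots $u,\bar u$ along the real axis from $y=0$ to $y_t$. Beyond $R_t$ they are real and lie in $[-1/2,1)$, and they do not meet the third root before $y_t$. For $T<0$ this uses that $s\mapsto s^2(|T|-\hat s)$ increases on $[0,|T|/2]$ and ends above $|T|^3/8$. So $Q_t$ is analytic and bounded on $[0,y_t)$. By Pringsheim's theorem, $\sum v_ky_t^{k-1}\leq C$.
\end{proof}

The potential is unbounded at $T=0$. The next lemma shows that crossing this time is harmless. From now on $\Ub_a$ is evaluated at the positions of the two particles.

\begin{lemma}\label{lem:cross}
Let $|T|\leq r\leq1$, and let $G$ be a random variable with values in $[0,1]$. Then
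\[
\E\Big[G\exp\Big(2\int_T^r|\Ub_a|\,\dd a\Big)\Big]\leq C\big(\E[G]+r^{10}\big).
\]
\end{lemma}
\begin{proof}
The negative part of $\Ub$ is bounded, so we may replace $|\Ub|$ by its positive part. Let $r_j=2^{-j}r$, and let $Y_j$ be the integral of this positive part over $r_{j+1}<|a|\leq r_j$. By Lemma \ref{lem:edge}(ii), $Y_j\leq3\log2$.

At a time $a$ with $|a|\leq x$, both particles are within $x^3$ of the right endpoint with probability at most $Cx^{10}$, by Lemma \ref{lem:edge}(i). Jensen's inequality and Lemma \ref{lem:edge}(ii) then give $\E[Y_j^{11}]\leq Cr_j^{10}$. So $Y_j>(j+1)^{-2}$ with probability at most $C(j+1)^{22}r_j^{10}$.

If $j$ is the last index for which this happens, the exponential is at most $C2^{6j}$. If there is no such index, it is at most $C$. The lemma follows because $\sum_j2^{6j}(j+1)^{22}2^{-10j}<\infty$.
\end{proof}

\subsection{Solving the equation}
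Theorem \ref{thm:exact} is the case $t=0$ of the next statement.

\begin{proposition}\label{prop:FK}
For every $t\geq0$,
\[
A_t(f,g)=\int_t^\infty\E\Big[f[\xi_t,\xi'_t]\,g[\xi_t,\xi'_t]\exp\Big(2\int_t^{t'}U_a\,\dd a\Big)\Big]\dd t'.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: two particles.} Let $L_t^\lambda$ and $L_t^\mu$ denote $L_t$ acting on each variable. Elementary identities for divided differences give
\begin{align*}
(L_tf)[\lambda,\mu]&=(L_t^\lambda+L_t^\mu+U_t)\,f[\lambda,\mu],\\
L_t(fg)&=fL_tg+gL_tf+\int f[\cdot,\nu]\,g[\cdot,\nu]\,\rho_t(\dd\nu).
\end{align*}
Set $\mathcal L_t=L_t^\lambda+L_t^\mu+2U_t$. Applying the second identity in each variable, we get
\begin{align*}
\mathcal L_t\big(f[\lambda,\mu]g[\lambda,\mu]\big)&=(L_tf)[\lambda,\mu]\,g[\lambda,\mu]+f[\lambda,\mu]\,(L_tg)[\lambda,\mu]\\
&\quad+2\int f[\lambda,\mu,\nu]\,g[\lambda,\mu,\nu]\,\rho_t(\dd\nu).
\end{align*}
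Let $B_t$ be the linear form on polynomials in $(\lambda,\mu)$ that solves, as a formal series in $z$,
\begin{equation}\label{eq:B}
-\partial_tB_t=B_t\circ\mathcal L_t+\rho_t\otimes\rho_t,\qquad p^{i+j+2}B_t(\lambda^i\mu^j)\big|_{p=0}=0 .
\end{equation}
Then $(f,g)\mapsto B_t(f[\lambda,\mu]g[\lambda,\mu])$ solves \eqref{eq:A}. By uniqueness it equals $A_t$.

\emph{Step 2: one particle.} Let $P_{t,t'}$ be the formal solution of $-\partial_tP_{t,t'}=P_{t,t'}L_t$ with $P_{t',t'}=\mathrm{Id}$. In the basis of monomials, the off-diagonal entries of $L_t$ have nonnegative coefficients. Hence so do all entries of $P_{t,t'}$. We claim that
\begin{equation}\label{eq:reverse}
(P_{t,t'}f)(\xi_{t'})=\E[f(\xi_t)\mid\xi_{t'}].
\end{equation}

Fix $t'$, work with series in $z$ and $1/y$, and put $g_t(\lambda)=1/(\omega_{t,t'}(y)-\lambda)$. We have $\partial_t\omega_{t,t'}=W_{t'}(y)=W_t(\omega_{t,t'})$. It follows that $\partial_tg_t=-W_t(\omega_{t,t'})g_t'=-\Delta_tg_t$. By \eqref{eq:burgers} and the product rule,
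\[
\partial_t\rho_t(fg_t)=\rho_t(g_t\Delta_tf)+\iint f[\lambda,\mu]\,g_t[\lambda,\mu]\,\dd\rho_t\,\dd\rho_t .
\]
Symmetrizing in the two variables, and then using \eqref{eq:tutte}, we find
\[
2\rho_t(g_t\Delta_tf)+\iint f[\lambda,\mu]\,g_t[\lambda,\mu]\,\dd\rho_t\,\dd\rho_t=\iint (f'g_t)[\lambda,\mu]\,\dd\rho_t\,\dd\rho_t=\rho_t(Q_tf'g_t).
\]
Thus $-\partial_t\rho_t(fg_t)=\rho_t(g_tL_tf)$. By uniqueness, $\rho_t(fg_t)=\rho_{t'}\big(P_{t,t'}f/(y-\cdot)\big)$.

Take for $f$ a monomial and extract the coefficient of $y^{-k-1}$. On the left we get a polynomial in the moments $W_j$, which converges at $z_0$. By \eqref{eq:xi} its value there is $\E[f(\xi_t)\xi_{t'}^k]$. On the right we get a series with nonnegative terms, which must then converge as well. We also have $\int|\lambda|^i\dd\rho_{t'}\leq CW_i(t')$, because $W_i(t')\geq W_1(t')W_{i-1}(t')$. So the series $P_{t,t'}f$ converges in $L^1(\rho_{t'})$, and \eqref{eq:reverse} follows.

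\emph{Step 3: summation.} Write $U_t=-p+\widetilde U_t$, where $\widetilde U_t=\sum v_kh_{k-1}$. Solve \eqref{eq:B} by variation of constants and expand in powers of $\widetilde U$. Each term is a time integral of alternating applications of $P\otimes P$ and of multiplication by $2\widetilde U$, times the scalar $\exp(-2\int p)$. On monomials all terms are nonnegative, so we may put $z=z_0$.

Consider the power series with nonnegative coefficients that converge in $L^1(\rho_t\otimes\rho_t)$. By Step 2, $P\otimes P$ acts on them as conditional expectation. Multiplication by $\widetilde U_t$ preserves them for $t\neq t_c$, by Lemma \ref{lem:edge}(iii). By the Markov property, the terms of the expansion are thus those obtained by expanding $\exp(2\int\widetilde U)$ inside the expectation in the statement. Lemma \ref{lem:cross} allows us to sum them. The integral over $t'$ converges by the last bound in Lemma \ref{lem:edge}(ii).
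\end{proof}

\begin{rek}
At $z=0$ we have $U_t=-p$, and the formula counts the bridges that separate the two corners of a plane tree. At first order in $z$, equation \eqref{eq:B} gives $A_0(\lambda,\lambda^2)=\frac{10}3z$. This agrees with a direct count: the triangle contributes $\frac43z$, and the maps with a self-loop contribute $2z$.
\end{rek}

\section{On the exponent $\Lambda$}\label{sec:exp}

\subsection{The self-similar process}
View $\xi$ in the coordinate $X$ of \eqref{eq:cubic}, and rescale $(X,T,u)$ by $(\delta^3,\delta,\delta)$. As $\delta\to0$, the transform \eqref{eq:xi} converges to \eqref{eq:eta} whenever the rescaled starting points converge. It tends to zero when they tend to $-\infty$. So \eqref{eq:eta} defines a Markov process, which is invariant under this scaling, and the finite-dimensional marginals converge.

By \eqref{eq:U}, the rescaled potential converges to $U^*$. It is uniformly bounded on compact time intervals in $(0,\infty)$, and it tends to zero if one particle tends to $-\infty$. Expanding the exponential, we see that Feynman--Kac expectations over such intervals converge. We refer to this as the \emph{edge convergence}.

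The transition density of $\eta$ from $\lambda$ at time $T$ to $\mu<-4T'^3/27$ at time $T'$ is
\begin{equation}\label{eq:dens}
\frac{(T'-T)\,\mathrm{Im}(u^2)}{\pi\,|u^3-Tu^2-\lambda|^2},\qquad u=u_{T'}(\mu+i0).
\end{equation}
It is positive. Its values at two starting points in a compact set have a ratio that is bounded uniformly in $\mu$.

For $x\in(-\infty,-4/27]^2$, define
\[
\cK f(x)=\E\Big[e^{2\int_1^2U^*_T\dd T}f\big(\eta_2/8,\eta_2'/8\big)\,\Big|\,(\eta_1,\eta_1')=x\Big].
\]

\begin{proposition}\label{prop:Lambda}
The limit \eqref{eq:Lambda} exists, and $8-\frac{27\sqrt3}{2\pi}\leq\Lambda\leq\frac45$. There is a compact square $K$ such that, as $j\to\infty$, both $\sup\cK^j1$ and $\inf_K\cK^j\mathbf1_K$ are equal to $2^{j\Lambda+o(j)}$.
\end{proposition}

\begin{proof}
\emph{Lower bound.} Take $T=1$. As a function of $\lambda=-s^2(s+1)$, the quantity $s^2$ is analytic off $[0,\infty)$ and grows like $|\lambda|^{2/3}$. Computing its jump across $y=w^2(w-1)$, for $w>1$, gives
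\begin{equation}\label{eq:Ustar}
U_1^*(\lambda,\mu)=-\frac{s^2-s'^2}{\lambda-\mu}=\int_0^\infty\frac{\nu(\dd y)}{(y-\lambda)(y-\mu)},\qquad \nu(\dd y)=\frac{(w-1)^{3/2}(3w+1)^{1/2}}{2\pi}\,\dd y .
\end{equation}
By \eqref{eq:eta}, $\E[1/(y-\eta_1)]=w^{-3}$. Substituting $1/w=2\cos\alpha-1$, we obtain
\[
\E[U^*_1]=\int w^{-6}\,\nu(\dd y)=\frac4\pi\int_0^{\pi/3}(1-\cos\alpha)(5-4\cos\alpha)\sin^2\alpha\,\dd\alpha=4-\frac{27\sqrt3}{4\pi}.
\]
By scaling and Jensen's inequality, the expectation in \eqref{eq:Lambda} is at least $S^{2\E[U_1^*]}$.

\emph{Existence.} By submultiplicativity, $\sup\cK^j1=2^{j\Lambda_0+o(j)}$ for some $\Lambda_0$, and $\Lambda_0>0$ by the previous step. We have $\cK1(x)\to1$ as $x\to\infty$. Choose a square $K$ with nonempty interior such that $\cK1\leq2^{\Lambda_0/2}$ outside $K$. Decomposing according to the first and last visits to $K$ gives
\[
\sup\cK^N1\leq 2^{N\Lambda_0/2}+CN\sum_{j\leq N}2^{(N-j)\Lambda_0/2}\sup_K\cK^j\mathbf1_K .
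\]
Hence $\limsup_j j^{-1}\log_2\sup_K\cK^j\mathbf1_K=\Lambda_0$. By \eqref{eq:dens} and the boundedness of $U^*$ on $[1,2]$, the supremum and the infimum over $K$ are within a constant factor. The infimum is supermultiplicative in $j$, so it equals $2^{j\Lambda_0+o(j)}$. Since $(\eta_1,\eta_1')\in K$ with positive probability, the limit \eqref{eq:Lambda} exists and equals $\Lambda_0$.

\emph{Upper bound.} Let $\sigma_T=T/s_T\in(0,3]$ and $g(\sigma)=2\sigma/(3+2\sigma)$. By \eqref{eq:Ustar} we have $2U^*(\lambda,\mu)\leq U^*(\lambda,\lambda)+U^*(\mu,\mu)$, that is,
\[
2U_T^*\leq\frac{g(\sigma_T)+g(\sigma'_T)}T .
\]
The law of $\eta_T$ has Cauchy transform $u_T^{-3}$. The function $u_T^{-4}$ is the Cauchy transform of a signed measure, and by \eqref{eq:eta} these signed measures are also transported by the transition kernel. On the cut, $2\,\mathrm{Re}\,u=s+T$ and $|u|^2=s(s+T)$. This gives $\mathrm{Im}(u^{-4})/\mathrm{Im}(u^{-3})=(\sigma-1)/T$. Therefore $(\sigma_T-1)/T$ is a backward martingale. In other words, $\sigma$ has drift $1-\sigma$ in the reversed time $-\log T$.

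Now take $f(\sigma)=19+6\sigma$. Then
\[
6(1-\sigma)+f(\sigma)\Big(g(\sigma)-\frac25\Big)=-\frac{24(\sigma-1)^2}{5(3+2\sigma)}\leq0 .
\]
So $f(\sigma_T)\exp\big(\int_T^S(g(\sigma_a)-\frac25)\frac{\dd a}a\big)$ is a supermartingale as $T$ decreases. Since $19\leq f\leq37$, we get $\E\exp\int_1^Sg(\sigma_a)\frac{\dd a}a\leq2S^{2/5}$. The two particles are independent, so $\Lambda\leq4/5$.
\end{proof}

Fix $\eps>0$ and a large $j$. The edge convergence holds along every sequence of starting points. It therefore transfers the two estimates of Proposition \ref{prop:Lambda} to $\xi$ on the interval $[T,2^jT]$, for all small $T$. Iterating them with the Markov property gives, for $0<r\leq1$ and every starting position at time $r$,
\begin{equation}\label{eq:up}
\E\Big[e^{2\int_r^1\Ub_a\dd a}\,\Big|\,\xi,\xi'\text{ at time }r\Big]\leq Cr^{-\Lambda-\eps}.
\end{equation}
If the rescaled starting position lies in the square $K$, the same expectation is at least $cr^{-\Lambda+\eps}$.

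\subsection{Estimates for segments}

\begin{proposition}\label{prop:mean}
Let $|T|\leq1$, $\ell=\ell_1+\ell_2\geq2$ and $r=\max(|T|,\ell^{-1/3})$. For every $\eps>0$,
\[
\kappa_t(\ell_1,\ell_2)\leq Cr^{-1}(\ell r^3)^{9/2},\qquad m_t(\ell_1,\ell_2)\leq Cr^{-1-\Lambda-\eps}(\ell r^3)^{9/2}.
\]
At $T=0$ we also have $m_{t_c}(\lfloor\ell/2\rfloor,\lceil\ell/2\rceil)\geq c\,\ell^{(1+\Lambda-\eps)/3}$ for large $\ell$.
\end{proposition}

\begin{proof}
Write $R=R_t$. The left endpoint contributes an exponentially smaller amount to the moments. So Lemma \ref{lem:edge}(i) gives
\begin{equation}\label{eq:Wlow}
W_\ell(t)\geq cR^\ell r^5(\ell r^3)^{-5/2},\qquad W_\ell(t_c)\asymp R^\ell\ell^{-5/3}.
\end{equation}
On the support we have $|\lambda|\leq Re^{-cd}$. Suppose $d\leq d'$. Since $\ell\geq r^{-3}$,
\[
|h_{\ell_1}h_{\ell_2}|\leq CR^\ell e^{-c\ell d}\min\big(\ell,(d'-d)^{-1}\big)^2\leq C\ell^2R^\ell G,\qquad G=\frac{e^{-cd/r^3}}{(1+d'/r^3)^{2}}.
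\]
For $x\geq r$ we have $\rho_t(d\leq x^3)\leq Cx^5$, whence $\E[G]\leq Cr^{10}$. With \eqref{eq:rate} and \eqref{eq:Wlow}, this proves the bound on $\kappa_t$.

By Lemma \ref{lem:edge}(ii),
\[
c\,e^{2\int_T^1\Ub}\leq\int_T^\infty e^{2\int_T^{T'}\Ub}\,\dd T'\leq C\,e^{2\int_T^1\Ub}.
\]
Insert this in Proposition \ref{prop:FK}. Use \eqref{eq:up} on $[r,1]$ and Lemma \ref{lem:cross} on $[T,r]$. We get $A_t\leq C\ell^2R^\ell r^{10-\Lambda-\eps}$, which is the bound on $m_t$.

For the lower bound, the product $h_{\ell_1}h_{\ell_2}$ can be negative only if the particle of larger modulus is negative. This part is exponentially small compared with $R^\ell$. Both particles start within $1/\ell=r^3$ of the right endpoint with probability at least $cr^{10}$, and then $h_{\ell_1}h_{\ell_2}\geq c\ell^2R^\ell$. From there, the edge convergence and \eqref{eq:dens} show that the rescaled pair lies in $K$ at time $r$ with probability at least $c$. Since $\Ub\geq-C$, the lower bound stated after \eqref{eq:up} gives $A_{t_c}\geq c\ell^2R^\ell r^{10-\Lambda+\eps}$. We conclude by \eqref{eq:Wlow}.
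\end{proof}

\section{Applications}\label{sec:app}

We now prove the statements on the diameter. We often use invariance under re-rooting. On the event that $M$ has at most $n$ faces, the expected number of loops with a given property is at most $3n$ times the probability that the root loop has it.

\subsection{Distances along a loop}

\begin{proposition}\label{prop:loop}
Let $\eps>0$. The following holds in $M$ with overwhelming probability as $V\to\infty$. For $t\in\{0,t_c\}$, any two vertices of a $t$-loop whose disk has at most $V$ triangles are at tree distance at most $V^{\theta+\eps}$.
\end{proposition}

\begin{proof}
Fix a large $B$. At the cost of a probability $O(V^{-B})$, we may assume that $M$ has at most $V^B$ faces. Call a loop or a segment of length $\ell$ at time $T$ \emph{regular} if
\[
\ell\leq V^\eps\max(|T|,V^{-1/4})^{-3}.
\]

\emph{Step 1: loops are regular.} Fix $|T|\leq1$ and put $z=z_0e^{-1/V}$. The weight of $t$-disks with perimeter $\ell$ and at most $V$ triangles is at most $\min(R_t^\ell,\,eW_\ell(t;z))$. The iteration of \eqref{eq:sub} started from $0$ is monotone. It shows that $W_t(y;z)\leq W(c_+;z)$ at the point $y=c_++tW(c_+;z)$. Hence $W_\ell(t;z)\leq Cy^\ell$, and $y\leq c(t)-ctV^{-3/4}$ by \eqref{eq:vol}.

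Combine this with Lemma \ref{lem:edge}(iii). The root loop has length $\ell$ and a disk with at most $V$ triangles with probability at most
\[
C\exp\big(-c\,\ell\max(|T|^3,V^{-3/4})\big).
\]
Take a union bound over loops, and over times in a grid of mesh $V^{-3B}$. Outside an event of probability $O(V^{-B})$, no cell of the grid contains the closing times of two edges. So, outside an event of probability $O(V^{-B})$, every loop with $|T|\leq1$ whose disk has at most $V$ triangles is regular. By the exponential tail from \cite{BCM}, we may also assume that every cluster at $T=1$ has at most $V^\eps$ vertices.

\emph{Step 2: few generations.} Start the branching process of Section \ref{sec:del} from a random $t$-disk with two marked corners. Kill a segment when it is not regular, and stop at $T=1$. By Proposition \ref{prop:mean}, a regular segment has
\[
m_t\leq m^*:=V^{\theta+7\eps},\qquad \kappa_t\leq CV^{5\eps}/\max(|T|,V^{-1/4}).
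\]
So the integral of the splitting rate along any line of descent is at most $V^{6\eps}$. The expected number of splits in generation $j$ is then at most $(2V^{6\eps})^j/j!$. With overwhelming probability there are at most $J=\lceil10V^{6\eps}\rceil$ generations.

\emph{Step 3: concentration.} Let $N_j$ be the number of splits in the first $j$ generations, and let $\bar N_j\leq m^*$ be its mean. Put $\beta=c_0/(m^*J)$ with $c_0$ small. We claim that, from every starting type and time,
\[
\E[e^{\beta N_j}]\leq1+a_j\beta\bar N_j,\qquad a_j=(1+C\beta m^*)^j\leq2\quad(j\leq J).
\]
Condition on the first split, and let $\bar N',\bar N''$ be the means of $N_{j-1}$ for the two children. The claim follows by induction from
\[
e^\beta(1+a\beta\bar N')(1+a\beta\bar N'')-1\leq a\beta(1+\bar N'+\bar N'')(1+C\beta m^*),\qquad a\in[1,2].
\]
By Markov's inequality, $N_J\leq m^*JV^\eps$ with overwhelming probability.

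Now take a union bound over loops and over pairs of corners. Every segment descending from the disk of a loop is again the disk of a loop, and has no more triangles. By Step 1, no segment is killed. The tree path therefore consists of $N_J$ edges and of $N_J+1$ paths inside clusters at $T=1$. Its length is at most $V^{\theta+16\eps}$. Since $\eps$ and $B$ are arbitrary, the proposition follows.
\end{proof}

\subsection{Chains of critical loops}
We recall the peeling process \cite{An,AC,CLG}. One explores either a Boltzmann triangulation of a polygon with a marked inner vertex, or the uniform infinite planar triangulation (UIPT). Peeling a boundary edge of the unexplored hole reveals its triangle, and fills in the piece that this triangle cuts off from the target.

The steps are a Doob transform of an independent sequence, called the half-plane law. Under that law a step adds a new vertex with probability $1/\sqrt3$, or swallows $j\geq0$ edges on one side with probability of order $(j+1)^{-5/2}$. The mean number of edges swallowed on each side is $1/(2\sqrt3)$. At perimeter $P$, the harmonic function is of order $P^{-1/2}$ for a marked vertex and $P^{1/2}$ for the UIPT.

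We run the exploration of \cite{AC} at $p_c$ in \emph{stages}. At the start of a stage, call the boundary of the hole \emph{old}, and let $P$ be its length. Declare an arc of $\lfloor P/2\rfloor$ old edges open. Call the other old edges \emph{free}, and replace their labels by fresh independent ones. One junction of the two arcs is the \emph{tip}.

A step reads the label of the free edge at the tip. If the edge is open, it joins the open arc. Otherwise we peel it, and the new boundary edges are free. The stage ends when the free arc is used up, when a peeling reaches or swallows the other junction, or when the marked vertex is found.

Under the half-plane law the lengths of both arcs are centred random walks, because $p_c/(1-p_c)=1/(2\sqrt3)$. Over $L^{3/2}$ steps and after division by $L$, they converge to two independent $3/2$-stable processes. As long as the perimeter stays within a constant factor of $P$, the Doob transform changes probabilities by a bounded factor.

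\begin{lemma}\label{lem:chain}
With overwhelming probability, any two vertices of $M_n$ are linked by a sequence of at most $\log^3n$ vertices in which consecutive terms are adjacent or lie on a common $t_c$-loop.
\end{lemma}

\begin{proof}
Mark a vertex of a Boltzmann triangulation, cut along the root edge, and run stages toward the marked vertex.

Consider a peeling step at which the tip is not an old vertex, and the true loop through the corner of the tip that contains the peeled edge. On one side of this loop, the tip is joined to the old boundary by truly open edges. On the other side, the peeled edge is joined to the old boundary by a chain of triangles crossing truly closed edges. So the loop passes through an old vertex. Every revealed triangle contains the current tip. Hence a stage increases by at most $2$ the number of links needed to reach the boundary of the hole.

It remains to count stages. A stage that starts at a perimeter in $[L,2L)$ has probability at least $c$ of making $cL^{3/2}$ peeling steps with perimeter in $[L/2,4L]$. From any starting perimeter, the expected total number of such peeling steps is $O(L^{3/2})$. Indeed, after the first visit to this interval the Doob transform costs a bounded factor, and the half-plane walk becomes negative with probability at least $c$ within $L^{3/2}$ steps of each visit.

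So the expected number of stages that start in $[L,2L)$ is bounded, uniformly in the initial state. By the Markov property this number has a uniform exponential tail. Only $O(\log n)$ dyadic values of $L$ occur in a map with $n$ faces. Conditioning on $n$ faces, and taking a union bound over the marked vertex, cost only a polynomial factor.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
Apply Proposition \ref{prop:loop} with $V=n$, and condition $M$ to have $n$ faces. The $0$-loops are the triangles. So, with overwhelming probability, every link in Lemma \ref{lem:chain} joins two vertices at tree distance at most $n^{\theta+\eps}$. Hence $\mathrm{diam}(\mathrm{MST}(M_n))\leq n^{\theta+\eps}\log^3n$ with overwhelming probability. The diameter is always at most $n+1$, so this also bounds its mean.
\end{proof}

\subsection{Long paths}

\begin{lemma}\label{lem:long}
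For every $\eps>0$, with probability tending to one, $M_n$ has a $t_c$-loop of length at least $n^{3/4-\eps}$.
\end{lemma}

\begin{proof}
We first work in the UIPT, and make $i=n^{3/4-\eps/2}$ peeling steps. By the scaling limit of \cite{CLG}, which holds for every peeling algorithm, the following have probability tending to one. The explored volume is $o(n)$ and the perimeter is $o(\sqrt n)$. Moreover, between steps $i/2$ and $i$ the perimeter stays above $L=n^{1/2-\eps/2}$. By the enumeration formula of \cite{Kr}, an exploration with volume $o(n)$ and perimeter $o(\sqrt n)$ has asymptotically the same law in $M_n$ and in the UIPT.

Cut each stage after three periods of $L^{3/2}$ steps. The number of stages between steps $i/2$ and $i$ then tends to infinity. A stage that starts at perimeter at least $L$ has conditional probability at least $c$ of satisfying all of the following:
\begin{itemize}
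\item both arcs stay within $L/4$ of their initial lengths;
\item during the last two periods, the free arc is longer than it was initially;
\item during the third period, the open arc is longer than it was at the end of the first, and at least $cL^{3/2}$ edges join it.
\end{itemize}
On this event no old edge is examined during the last two periods. The edges that join the open arc in the third period are therefore connected by truly open edges. Their revealed triangles are connected across truly closed edges, since they all descend from the last old edge examined. So these edges lie on a single loop, whose length is at least $cn^{3/4-3\eps/4}$.
\end{proof}

\begin{proposition}\label{prop:disk}
Let $\eps>0$. With overwhelming probability as $\ell\to\infty$, a random $t_c$-disk with perimeter $\ell$ has two outer vertices at tree distance at least $\ell^{4\theta/3-\eps}$.
\end{proposition}

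\begin{proof}
Write $R=R_{t_c}$. Let $\mathcal D$ be a $t_c$-disk with a random perimeter, equal to $j$ with probability proportional to $W_j(t_c)R^{-j}$. By \eqref{eq:Wlow} this probability is of order $j^{-5/3}$.

\emph{Step 1: a second moment bound.} Condition $\mathcal D$ to have perimeter in $[k,2k]$. Let $D$ be the tree distance between the root corner and the opposite outer corner, and let $F$ be the number of triangles. Fix a small $\delta>0$. Proposition \ref{prop:mean} gives $\E[D]\geq ck^{4\theta/3-\delta}$.

Differentiating \eqref{eq:sub} gives $\partial_zW_t(y)=\partial_zW(x)/(1+tW'(x))$, where $x=y-tW_t(y)$. Take $t=t_c$ and $y=R+1/k$. Then $u\asymp k^{-1/3}$ in \eqref{eq:cubic}, the numerator is $O(1/u)$ by \eqref{eq:vol}, and the denominator is of order $u$. So the derivative is $O(k^{2/3})$. The conditioning has probability of order $k^{-2/3}$, whence $\E[F]\leq Ck^{4/3}$.

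A root loop of any given length in $[k,2k]$ occurs in $M$ with probability at least $ck^{-10/3}$. So Proposition \ref{prop:loop} shows that, for $V\geq k^{4/3}$, the event $\{F\leq V,\ D>V^{\theta+\delta}\}$ has probability smaller than any power of $V$. We also have $D\leq C(F+k)$, and $2\theta+2\delta<1$ by Proposition \ref{prop:Lambda}. Summing over dyadic $V$ and using $\P(F>V)\leq Ck^{4/3}/V$, we get
\[
\E[D^2]\leq Ck^{\frac43(2\theta+2\delta)}.
\]
By the Paley--Zygmund inequality, $D\geq ck^{4\theta/3-\delta}$ with probability at least $ck^{-5\delta}$. We call the disk \emph{good} in that case.

\emph{Step 2: many independent trials.} A nontrivial $t_c$-disk consists of the block of its root edge, together with one $t_c$-disk attached at each outer vertex of that block. Here a block is either a single edge or a triangulation with simple boundary. Iterating this decomposition codes $\mathcal D$ by a Galton--Watson tree whose nodes carry independent blocks. The number of edges of the tree is the perimeter.

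In depth-first order, the nodes form the beginning of an independent and identically distributed sequence. We obtain a random $t_c$-disk with perimeter $\ell$ by conditioning the first tree of this sequence to have $\ell+1$ nodes. That event has probability of order $\ell^{-5/3}$.

Take $k=\ell^{1-6\delta}$, and cut the first $\ell$ indices into windows of length $4k$. Read from the start of a window, the unconditioned sequence codes independent copies of $\mathcal D$, whose perimeters have a tail of order $x^{-2/3}$. With probability at least $c$, the first copy with perimeter at least $k$ starts within $k$ indices and has perimeter at most $2k$. So each window contains a complete good copy with probability at least $ck^{-5\delta}$, independently of the other windows. The probability that all windows fail is at most $\exp(-c\ell^{\delta})$. It remains smaller than any power of $\ell$ after the conditioning.

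Under the conditioning, a complete copy inside a window is a sub-disk attached to the rest by one vertex. The minimal spanning tree restricts to the minimal spanning tree of that sub-disk, and the outer vertices of the sub-disk are outer vertices of the whole. We obtain two outer vertices at distance at least $ck^{4\theta/3-\delta}$. Since $\delta$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
Apply Proposition \ref{prop:disk} to the root loop of $M$, re-root, and condition on $n$ faces. With overwhelming probability, every $t_c$-loop of $M_n$ with length $\ell\geq n^{3/4-\eps}$ has two vertices at distance at least $\ell^{4\theta/3-\eps}$ in the minimal spanning tree of its disk. The path between them lies in a critical cluster, so it is a path of $\mathrm{MST}(M_n)$. By Lemma \ref{lem:long}, such a loop exists with probability tending to one. This gives the lower bounds on the diameter and on its mean. The bounds on $\theta$ are those of Proposition \ref{prop:Lambda}.
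\end{proof}

\subsection{A conjectural scaling limit}
This last subsection contains no proofs. The long path found above lies in one critical cluster, and the supercritical edges do not change the exponent. It is natural to expect that the branching process of segments has a self-similar limit, and that tree distances converge to the limits of its additive martingales.

\begin{conj}
The tree $\mathrm{MST}(M_n)$, with distances divided by $n^\theta$, converges in law for the Gromov--Hausdorff topology to a compact real tree of Hausdorff dimension $1/\theta$. Up to a scale factor, the limit is the same for all critical Boltzmann maps with bounded face degrees.
\end{conj}

The second sentence is suggested by the fact that the face degrees enter the equations of Section \ref{sec:dec} only through $\rho$, while the process $\eta$ depends only on the exponent $3/2$ with which the density of $\rho$ vanishes at $c_+$. We do not expect $\theta$ to give the Euclidean exponent through the KPZ relation, because the order in which pivotal edges close depends on the random geometry.

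\end{document}
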